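# An asymptotic formula for the n-queens problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q(n)$ be the number of ways to place $n$ nonattacking queens on an $n\times n$ board. Simkin determined $Q(n)$ up to a factor $\mathrm e^{o(n)}$. We prove that
$$Q(n)=\bigl(C+O(1/n)\bigr)\,n!\,\mathrm e^{-(\alpha-1)n},$$
where $\alpha\approx1.944$ is Simkin's constant and $C>0$ is given by a Fredholm determinant. We also count placements of $q$ nonattacking queens with relative error $O(1/n)$, uniformly for $\delta n\le q\le n$, and obtain a corresponding formula for every rider with at least two moves. These results follow from a general theorem on hypergraph matchings.

## 1. Introduction

A *rider* is a piece that attacks along whole lines in finitely many lattice directions. Let $u(q;n)$ count the placements of $q$ identical nonattacking riders on $[n]^2$. For queens, $Q(n)=u(n;n)$.

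Chaiken, Hanusa and Zaslavsky [CHZ] study $u(q;n)$ for fixed $q$, where it is a quasipolynomial in $n$. For partial queens they compute its four leading coefficients. The successive terms have relative size about $(q^2/n)^i$, so they do not reach the classical case $q=n$.

For that case, after bounds by Luria [Lu], Luria–Simkin [LS] and Bowtell–Keevash [BK], Simkin [S] proved that
$$\log Q(n)=n\log n-\alpha n+o(n).$$
He also showed that a random solution has a limiting macroscopic distribution. Nobel, Agrawal and Boyd [NAB] computed $\alpha\approx1.944001$. To my knowledge, Simkin's estimate is the best previously known.

Asymptotic formulas are known for some related problems. Examples are toroidal semiqueens [EMM], permanents of dense doubly stochastic matrices [M], and Mallows partition functions [T]. For matchings in regular linear hypergraphs, Lee [Le] found the first sublinear term in the logarithm of the count.

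### 1.1. The n-queens problem

Let $\Sigma=[-\frac12,\frac12]^2$. Given functions $\varphi_1,\varphi_2$ on $[-\frac12,\frac12]$ and $\varphi_3,\varphi_4$ on $[-1,1]$, put
$$g(s,t)=\exp\bigl(\varphi_1(s)+\varphi_2(t)+\varphi_3(s+t)+\varphi_4(s-t)\bigr)$$
on $\Sigma$, and $g=0$ elsewhere. Consider the equations
$$
\begin{gathered}
\int g(s,t)\,dt=\int g(s,t)\,ds=1,\\
\mathrm e^{\varphi_3(z)}+\int g(s,z-s)\,ds=\mathrm e^{\varphi_4(z)}+\int g(s,s-z)\,ds=1.
\end{gathered}\tag{1}
$$

Let $\Omega$ be the space of lines meeting $\Sigma$ in the four queen directions. Parametrize the four families by $s$, $t$, $s+t$ and $s-t$, with Lebesgue measure. Split each diagonal into a black copy and a white copy, each carrying half the measure.

Let $\mathcal K$ be the operator on $L^2(\Omega)$ with kernel $g(\ell\cap\ell')$, taken to be $0$ for parallel lines and for diagonals of opposite colours. Let $\chi$ equal $1$ on the first family, $-1$ on the second, and $0$ on the diagonals. Equations (1) give $\mathcal K\chi=-\chi$. Define the regularized Fredholm determinant
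$$\mathcal D=\prod_\lambda(1+\lambda)\mathrm e^{-\lambda},$$
where $\lambda$ runs over the eigenvalues of $\mathcal K$ on $\chi^\perp$.

**Theorem 1.** *Equations (1) have a Lipschitz solution. The function $g$ is unique, and $\mathcal D>0$. With $\alpha=3+\sum_i\int\varphi_i$,*
$$Q(n)=\bigl(C+O(1/n)\bigr)\,n!\,\mathrm e^{-(\alpha-1)n},\qquad
C=\sqrt{\frac{2}{\mathrm e\,\mathcal D}}\;\exp\Bigl(-\frac32\iint g^2\Bigr).$$
*Moreover, rescale the board to $\Sigma$ and fix $j$. Any $j$ mutually nonattacking cells $c_1,\dots,c_j$ are all occupied in a uniformly random solution with probability*
$$\bigl(1+O_j(1/n)\bigr)\prod_{i=1}^j\frac{g(c_i)}n.$$

In particular, $\alpha$ is Simkin's constant, and $Q(n+1)/Q(n)=\mathrm e^{1-\alpha}n+O(1)$. The proof does not use Simkin's theorem.

I have not evaluated $C$ numerically. The known values of $Q(n)$ for $24\le n\le27$ (OEIS A000170) all give $Q(n)\mathrm e^{(\alpha-1)n}/n!\approx2.53$.

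### 1.2. The q-riders problem

Fix a rider with $k\ge2$ directions. Let $\mathcal L$ be the set of lines in these directions that meet $[n]^2$. Choose two of the directions, with line sets $\mathcal L_1,\mathcal L_2$, and put $r_i=|\mathcal L_i|-q$. For cell weights $x$, define the *slack* of a line by $p_\ell=1-\sum_{c\in\ell}x_c$.

Call $(q,n)$ *$K$-feasible* if there are cell weights in $[\frac1{Kn},\frac Kn]$, with sum $q$, satisfying one of the following conditions.

* **(A)** Every slack is at least $1/K$.
* **(B)** The sets $\mathcal L_1,\mathcal L_2$ are the rows and columns, their slacks all equal $1-q/n\ge0$, and every other slack is at least $1/K$.

Let $x$ be the unique maximizer of
$$\mathcal S(x)=-\sum_cx_c\log x_c-\sum_\ell p_\ell\log p_\ell$$
subject to $x\ge0$, $p\ge0$ and $\sum x_c=q$. Let $A_{\ell\ell'}=x_c$ if $\ell\ne\ell'$ meet in the cell $c$, and let all other entries of $A$ be $0$. Let $p^{(i)}$ be the restriction of $p$ to $\mathcal L_i$, extended by zero, and put
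$$M=I+A-\sum_{i:\,r_i>0}\frac{p^{(i)}(p^{(i)})^{\mathsf T}}{r_i}.$$
Write $\det'$ for the product of the nonzero eigenvalues.

**Theorem 2.** *Uniformly over $K$-feasible pairs,*
$$
\begin{aligned}
u(q;n)={}&\bigl(1+O(1/n)\bigr)\Bigl(\prod_{i=1}^2\frac{r_i^{r_i}\mathrm e^{-r_i}}{r_i!}\Bigr)\sqrt{\frac{2\pi(|\mathcal L_1|+|\mathcal L_2|)}{\det' M}}\\
&\times\exp\Bigl(\mathcal S(x)-(k-1)q-\frac{(k-1)(k-2)}4\sum_cx_c^2\Bigr).
\end{aligned}
$$
*For fixed $\delta>0$, this covers every rider with $k\ge2$ for $\delta n\le q\le(1-\delta)n$. It covers the queen and the semiqueen for all $\delta n\le q\le n$.*

The theorems do not cover $q=o(n)$ or the full toroidal problem.

### 1.3. Method

The count $Z$ satisfies a deletion recursion. We construct an explicit function $F$ that satisfies the same recursion with relative error $O(n^{-2})$. Thus $Z/F$ is nearly harmonic for random deletion. A Liouville lemma and a maximum principle show that $Z/F$ is nearly constant. Interpolation to the rook problem then identifies the constant as $1$.

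Scaling was combined with the deletion recursion by Barvinok and Samorodnitsky [BS]. Comparing a count with an approximate solution of its recursion follows the strategy of Liebenau and Wormald [LW]. The form of $F$ is suggested by the loop corrections to the Bethe approximation [CC]. Step 2 of the Liouville lemma adapts the classical extremal proof of the Choquet–Deny theorem.

## 2. The general theorem

Fix $k\ge2$ and $K\ge1$, and let $n$ be large. Implicit constants depend only on $k$ and $K$ unless indicated otherwise.

A *system* has a vertex set $V=X\sqcup Y\sqcup W$ with $|X|=|Y|$. Vertices in $X\cup Y$ are *hard*, and those in $W$ are *soft*. It also has a family of nonempty *edges* with two properties.

* There is a family of *blocks* of size at most $k$, any two sharing at most one vertex, such that every edge lies in a block.
* Every edge has either no hard vertex, or exactly one in $X$ and one in $Y$.

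For $n$ queens, the rows and columns will be hard and the diagonals soft.

The *atoms* are the soft singletons and the pairs $\{i,j\}$ with $i\in X$, $j\in Y$. We assume that all atoms are edges, adding them with weight zero if necessary. Put $\chi=1_X-1_Y$. A set $U$ is *balanced* if $1_U\perp\chi$, or equivalently if it is a disjoint union of atoms. A balanced set, with the edges it contains, is again a system.

A *weight* $w$ assigns a nonnegative number to each edge. Define
$$Z_w(U)=\sum_{\substack{\text{partitions of }U\\\text{into edges}}}\ \prod_e w_e,\qquad
w[T]=\sum_{e\supseteq T}w_e,\qquad
H(w)=\sum_ew_e1_e1_e^{\mathsf T}.$$
Note that $H(w)\chi=0$. The weight is *stochastic* if $w[v]=1$ for all $v$. It is *$K$-tame* if:

* **(T1)** $|V|\le Kn$, and either $X=\varnothing$ or $|X|\ge n/K$.
* **(T2)** $w[v]\le K$ for all $v$, and $w[uv]\le K/n$ for all $u\ne v$.
* **(T3)** $w_{\{v\}}\ge1/K$ for every soft $v$.
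* **(T4)** $\langle\theta,H(w)\theta\rangle\ge\|\theta\|_2^2/K$ for all $\theta\perp\chi$.

"Tame" means $O(1)$-tame.

**Theorem 3.** *Let $x$ be stochastic and $K$-tame. Put $\Gamma=1$ if $X=\varnothing$, and $\Gamma=\sqrt{4\pi|X|}$ otherwise. Then*
$$Z_x(V)=\frac{(1+O(1/n))\,\Gamma}{\sqrt{\det'H(x)}}\exp\Bigl(-\sum_e(|e|-1)x_e+\frac12\sum_{|T|\ge3}(-1)^{|T|}x[T]^2\Bigr).$$
*For balanced $S$ of bounded size, $Z_x(V\setminus S)/Z_x(V)=1+O_{|S|}(1/n)$.*

## 3. The comparison function

### 3.1. Scaling

Write $\widetilde H=H+\chi\chi^{\mathsf T}/n$ and $G=\widetilde H^{-1}$.

**Lemma 4.** *Let $w$ be tame and $D=\operatorname{diag}(w[v])$. Then $D^{-1}$ is bounded, and every entry of $G-D^{-1}$ is $O(1/n)$. Hence $G$ has bounded norm on $\ell^1$ and $\ell^\infty$. Also, $GH\theta=\theta$ for $\theta\perp\chi$.*

*Proof.* By (T1) and (T4), $\widetilde H\succeq cI$ for a constant $c>0$. In particular $w[v]\ge c-1/n$. The matrix $N=\widetilde H-D$ has entries $O(1/n)$, so its rows have $\ell^2$-norm $O(n^{-1/2})$. The estimate now follows from
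$$G=D^{-1}-D^{-1}ND^{-1}+D^{-1}NGND^{-1}.$$
The last assertion holds because $\widetilde H=H$ on $\chi^\perp$. ∎

For $\theta\in\mathbb R^V$, let $\theta(e)=\sum_{v\in e}\theta_v$. The *scaling* $w^\theta$ is given by $w^\theta_e=w_e\exp\theta(e)$. It is stochastic exactly when $\theta$ minimizes the convex function
$$\Phi_w(\theta)=\sum_ew_e\exp\theta(e)-\sum_v(\theta_v+1).$$
This function is invariant under adding multiples of $\chi$, and its Hessian is $H(w^\theta)$. A tame stochastic scaling is therefore unique.

Call $w$ *comparable* to $y$ if $w_e=y_e\exp c_e$ with $c_e=O(1)$. A weight comparable to a tame weight is tame.

**Lemma 5.** *There are constants $\varepsilon_0,\varepsilon>0$ with the following properties.*

*(a) Suppose $y$ is $K$-tame, $\max_v|y[v]-1|\le\varepsilon_0$, and $w$ is comparable to $y$. Then $w$ has a stochastic scaling with $\|\theta\|_\infty=O(1)$. If $X=\varnothing$, this conclusion holds for every tame $w$.*

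*(b) Suppose $w$ is tame, $w^\theta$ is stochastic, $\theta\perp\chi$ and $\|\theta\|_\infty=O(1)$. Then $\|\theta\|_\infty=O(\max_v|w[v]-1|)$.*

*(c) Suppose $x$ is stochastic and $K$-tame, and $U$ is balanced with $|V\setminus U|\le\varepsilon n$. Then $x|_U$ has a tame stochastic scaling with $\|\theta\|_\infty=O(|V\setminus U|/n)$.*

*Proof.* (a) For $\theta\perp\chi$, Lemma 4 gives
$$\|\theta\|_1=O(\|H(y)\theta\|_1)=O\Bigl(\sum_ey_e|\theta(e)|\Bigr).$$
Also,
$$\Phi_w(\theta)=\sum_ey_e\bigl(\mathrm e^{c_e+\theta(e)}-\theta(e)\bigr)-\sum_v(1-y[v])\theta_v-|V|.$$
Since $\mathrm e^{c_e+t}-t\ge|t|-O(1)$, for small $\varepsilon_0$ we get $\Phi_w(\theta)\ge c\|\theta\|_1-O(n)$. As $\Phi_w(0)=O(n)$, there is a minimizer with $\|\theta\|_1=O(n)$.

At this minimizer, Jensen's inequality and (T2) give
$$1=\sum_{e\ni v}y_e\mathrm e^{c_e+\theta(e)}\ge y[v]\exp\Bigl(\theta_v-O(1)-\frac{K\|\theta\|_1}{n\,y[v]}\Bigr).$$
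So all coordinates are bounded above. The equation $w^\theta[v]=1$ then bounds each $\theta_v$ below.

If $X=\varnothing$, condition (T3) makes $\Phi_w$ coercive and bounds the minimizer above. The lower bound follows as before.

(b) Put $\bar w_e=w_e(\mathrm e^{\theta(e)}-1)/\theta(e)$, interpreted as $w_e$ when $\theta(e)=0$. This weight is tame, and $(H(\bar w)\theta)_v=1-w[v]$. Apply Lemma 4.

(c) The matrix $H(x|_U)$ differs from a principal submatrix of $H(x)$ by a matrix with absolute row sums at most $kK\varepsilon$. So $x|_U$ is $2K$-tame for small $\varepsilon$. Its vertex sums differ from $1$ by at most $K|V\setminus U|/n$. Apply (a) and (b). ∎

### 3.2. An approximate solution of the deletion recursion

Suppose $w$ has a tame stochastic scaling $x$. Define
$$\log F_w(V)=\min\Phi_w+\Psi(x)+\log\gamma,$$
where
$$\Psi(x)=-\frac12\log\det\widetilde H(x)+\frac12\sum_{|T|\ge3}(-1)^{|T|}x[T]^2.$$
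Here $\gamma=1$ if $X=\varnothing$, and $\gamma=\sqrt{2\pi/n}\,\|\chi\|_2^2$ otherwise. Define $F_w(U)$ in the same way from $w|_U$. We record three facts.

* For stochastic $x$, $F_x(V)$ is the main term in Theorem 3. Indeed, $\det\widetilde H=(\|\chi\|_2^2/n)\det'H$ when $X\ne\varnothing$.
* Multiplying the weights of all edges through one vertex by $\lambda$ multiplies both $F$ and $Z$ by $\lambda$. We call this *homogeneity*.
* $\Psi(x)=O(1)$. The sum is bounded by (T2). The matrix $\widetilde H-I$ has bounded trace and Hilbert–Schmidt norm, and $\widetilde H\succeq cI$.

**Lemma 6.** *Let $x$ be tame and stochastic. For every edge $e$,*
$$\frac{F_x(V\setminus e)}{F_x(V)}=\frac{\partial\log F_w(V)}{\partial w_e}\Big|_{w=x}+O(n^{-2})=1+O(1/n).$$
*Consequently, for every vertex $v$,*
$$\sum_{e\ni v}x_e\frac{F_x(V\setminus e)}{F_x(V)}=1+O(n^{-2}).$$

*Proof.* The second assertion follows from the first by homogeneity.

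Write $H=I+A$ and $G=I+B$. The entries of $A$ and $B$ are $O(1/n)$, and $A$ has zero diagonal. Let $\Pi$ be the orthogonal projection onto the span of $\chi$. Since $GH=I-\Pi$ and $\Pi1_e=0$,
$$A+B+BA=-\Pi,\qquad GA1_e=-B1_e.\tag{2}$$
Put $b_{\{u,v\}}=-B_{uv}$ for pairs, and $b_T=(-1)^{|T|}x[T]$ for $|T|\ge3$. For each edge $f$, set
$$\psi_f=\sum_{T\subseteq f,\ |T|\ge2}b_T=O(1/n).$$

*The derivative.* By the implicit function theorem on $\chi^\perp$, $F$ extends smoothly to a neighbourhood of $x$. Varying $w_e$ at unit speed gives $\dot\theta=-G1_e$, and hence
$$\dot x_f=1_{f=e}-x_f\langle1_f,G1_e\rangle.$$
The derivative of $\min\Phi_w$ is $1$. The diagonal of $H$ stays fixed, so the derivative of $\Psi$ is $\sum_Tb_T\dot x[T]=\sum_f\psi_f\dot x_f$. Thus
$$\frac{\partial\log F}{\partial w_e}=1+\kappa,\qquad
\kappa=\psi_e-\sum_fx_f\psi_f\langle1_f,G1_e\rangle=O(1/n).$$
It remains to show that deleting the vertices of $e$ changes $\log F$ by $\kappa+O(n^{-2})$. In the rest of this proof, $\simeq$ means equality up to $O(n^{-2})$.

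*The new scaling.* Put $U=V\setminus e$. Let $\theta\perp\chi$ scale $x|_U$ to a stochastic weight $x'$, and extend both $\theta$ and $x'$ by zero. By Lemma 5(c), $\|\theta\|_\infty=O(1/n)$. For nonempty $T\subseteq U$, put
$$a_T=\sum_{f\supseteq T,\ f\cap e\ne\varnothing}x_f=O(1/n).$$
Let $a$ be the vector $(a_v)_{v\in U}$, extended by zero. Stochasticity of $x'$ says
$$\sum_{v\in f\subseteq U}x_f(\mathrm e^{\theta(f)}-1)=a_v\qquad(v\in U).\tag{3}$$
Hence $H\theta-a$ has entries $O(n^{-2})$ on $U$ and $O(1/n)$ on $e$. Edges meeting $e$ at least twice have total weight $O(1/n)$, so $\|a-A1_e\|_1=O(1/n)$. Applying $G$ and using (2), we obtain
$$\|\theta+B1_e\|_1=O(1/n).$$
Treating separately the edges that meet $e$ and those that do not, we deduce
$$\sum_f\bigl|x'_f-x_f+x_f\langle1_f,G1_e\rangle\bigr|=O(1/n).\tag{4}$$

*The change in $\min\Phi$.* By inclusion–exclusion,
$$\Phi_{x|_U}(0)-\Phi_x(0)=\sum_{T\subseteq e,\ |T|\ge2}(-1)^{|T|}x[T].$$
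Multiplying (3) by $\theta_v$ and summing gives $\sum_{f\subseteq U}x_f\theta(f)^2\simeq\langle a,\theta\rangle$. Therefore
$$\Phi_{x|_U}(\theta)-\Phi_{x|_U}(0)\simeq-\tfrac12\langle a,\theta\rangle\simeq\tfrac12\langle A1_e,B1_e\rangle=-\tfrac12\langle1_e,(A+B)1_e\rangle.$$
With $\beta=\sum_{v\in e}B_{vv}$, these two formulas give
$$\min\Phi_{x|_U}-\min\Phi_x\simeq\psi_e-\beta/2.\tag{5}$$

*The change in $\Psi$.* For $|T|\ge2$, put $\Delta_T=x'[T]-x[T]$. Then $\Delta_T=-x[T]$ if $T$ meets $e$, and $\Delta_T=-a_T+O(x[T]/n)$ otherwise.

Let $\Delta=(\Delta_{uv})_{u,v\in U}$, with zero diagonal. Its absolute row sums are $O(1/n)$. Hence both $\|\Delta\|_{\rm op}$ and $\|\Delta\|_{\rm HS}^2$ are $O(1/n)$.

We have $\widetilde H(x')=\widetilde H_{U\times U}+\Delta$. The Schur complement formulas give
$$\log\det\widetilde H_{U\times U}-\log\det\widetilde H=\log\det G_{e\times e}\simeq\beta$$
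and $(\widetilde H_{U\times U})^{-1}=I+B'$, where $B'_{uv}\simeq B_{uv}$. The entries of $B'\Delta$ are $O(n^{-2})$. Expanding the logarithm to second order gives
$$\log\det\bigl(I+(I+B')\Delta\bigr)\simeq\operatorname{tr}(B_{U\times U}\Delta)-\tfrac12\operatorname{tr}\Delta^2.$$
Thus
$$\Psi(x')-\Psi(x)\simeq-\frac\beta2+\sum_T{}^{*}\Bigl(b_T\Delta_T+\frac12(-1)^{|T|}\Delta_T^2\Bigr),\tag{6}$$
where the sum is over all $|T|\ge2$ except pairs that meet $e$.

We claim that the quadratic terms in (6) sum to $O(n^{-2})$. Only sets contained in a block contribute. At most one block meets $e$ in two or more vertices, and its subsets contribute $O(n^{-2})$. Any other contributing $T\subseteq U$ lies in a unique block, which meets $e$ at most once. For such $T$,
$$a_T^2=\sum_{v\in e}\Delta_{T\cup\{v\}}^2,$$
and the sets $T$ and $T\cup\{v\}$ have opposite signs in (6). The claim follows because
$$\sum_{T\subseteq U,\ |T|\ge2}|\Delta_T^2-a_T^2|=O\Bigl(\sum_T\frac{a_Tx[T]}n+\sum_T\frac{x[T]^2}{n^2}\Bigr)=O(n^{-2}).$$

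By (2), the linear terms omitted from (6) sum to
$$\sum_{|T|=2,\ T\cap e\ne\varnothing}b_T\Delta_T\simeq\sum_{v\in e}(BA)_{vv}=-\beta-\sum_{v\in e}\Pi_{vv}.$$
The change in $\log\gamma$ is $\simeq-\sum_{v\in e}\Pi_{vv}$. So the change in $\Psi+\log\gamma$ is
$$\simeq\frac\beta2+\sum_{|T|\ge2}b_T\Delta_T=\frac\beta2+\sum_f\psi_f(x'_f-x_f).$$
Adding (5) and using (4), the change in $\log F$ is $\simeq\kappa$. ∎

## 4. A Liouville lemma

For a function $h$ on balanced sets, write $\nabla_Sh(T)=h(T\cup S)-h(T)$ when $S$ and $T$ are disjoint.

**Lemma 7.** *There are constants $L$ and $\delta>0$ such that the following holds for large $n$. Let $x$ be stochastic and $K$-tame. Let $\rho$ be a real function on the balanced sets of size at most $L+k$. Suppose that, whenever $|T|\le L$, we have $|\nabla_a\rho(T)|\le1$ for all atoms $a$ disjoint from $T$, and*
$$\Bigl|\sum_{e\ni v,\ e\cap T=\varnothing}x_e\nabla_e\rho(T)\Bigr|\le\delta\qquad(v\notin T).\tag{7}$$
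*Then $|\nabla_a\rho(\varnothing)|\le1/4$ for every atom $a$.*

*Proof.* Otherwise there is a sequence of counterexamples with $n,L\to\infty$ and $\delta\to0$. We work along this sequence. Estimates involving $o(1)$ are uniform over sets $T$ of size at most $r$, for each fixed $r$.

We allow a function to be defined only on sets that avoid a *forbidden set* of size $o(n)$. Call it *harmonic* if its sums in (7), omitting forbidden vertices and edges that meet them, are $o(1)$. Call it *bounded* if its absolute value is at most $C_0+o(1)$, with $C_0$ independent of $r$.

By (T2), the edges through $v$ that meet a given set of $o(n)$ other vertices have total weight $o(1)$. Hence differences of $\rho$ by atoms are bounded and harmonic. The same holds for differences and translates of a bounded harmonic function by sets of bounded size.

To *expand* a current set at a vertex $v$, choose $e\ni v$ with probability $x_e$ and add $e$ to the set. A *collision* occurs if $e$ meets the current set or the forbidden set. In a bounded number of expansions at unused, unforbidden vertices, or at uniformly random vertices of $X$, collisions have probability $o(1)$. We discard those outcomes. Such a procedure changes the expectation of a bounded harmonic function by $o(1)$, even if the vertices and the stopping time are chosen adaptively using extra randomness.

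**Step 1.** *If $u\ge-o(1)$ is bounded and harmonic, and $u(\varnothing)=o(1)$, then $u(T)=o(1)$.*

Replacing $u$ by $\max(u,0)$, assume $u\ge0$. By translation and induction, it suffices to treat an arbitrary sequence of atoms. For soft $v$, harmonicity and (T3) give
$$u(T\cup\{v\})\le Ku(T)+o(1).\tag{8}$$
This settles soft atoms.

Now let $a=\{i,j\}$ with $i\in X$ and $j\in Y$, and put $m=|X|$. The matrix $P=(x[i'j'])_{i'\in X,\,j'\in Y}$ is doubly stochastic, with entries at most $K/n$. By (T4), applied to vectors supported on $X\cup Y$, its second singular value is at most $1-1/K$. The rows and columns of $P$ have squared norm at most $K/n$, so
$$\Bigl|\bigl((PP^{\mathsf T})^dP\bigr)_{ij}-\frac1m\Bigr|\le\frac Kn\Bigl(1-\frac1K\Bigr)^{2d-1}.$$
Fix $d=d(K)\ge1$ for which this entry is at least $1/(2m)$.

Starting from a current set $T\cup a$, an *attempt* is the following procedure.

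1. For $s=1,\dots,d$, expand at a uniformly random $i_s\in X$. Let $j_s$ be the $Y$-vertex of the chosen edge. Put $i_0=i$ and $j_{d+1}=j$.
2. Independently for $s=0,\dots,d$, mark at most one edge $f_s\supseteq\{i_s,j_{s+1}\}$, choosing each such edge $f$ with probability $nx_f/K$. If no edge is marked for some $s$, the attempt fails.
3. Expand in turn at each soft vertex of $\bigcup f_s$ that is not in the current set. The attempt fails as soon as a nonsingleton is chosen. Otherwise it succeeds.

Ignoring collisions, all the edges are marked with probability
$$m^{-d}(n/K)^{d+1}\bigl((PP^{\mathsf T})^dP\bigr)_{ij}\ge\tfrac12K^{-2d-2}.$$
By (T3), an attempt therefore succeeds with probability at least a constant $c>0$.

A specified tuple $(f_0,\dots,f_d)$ is marked with probability at most
$$m^{-d}\prod_{s=1}^dx[i_sj_s]\prod_{s=0}^d\frac{nx_{f_s}}K\ \le\ m^{1-d}\prod_{s=0}^dx_{f_s}.$$
The right side is the probability of drawing this tuple in a different procedure: start from $T$ and expand at $i$, then at $d-1$ uniformly random vertices of $X$, and then at $j$. Consequently, except with probability $o(1)$, the marked edges avoid one another, $T$ and the forbidden set. Discarding that exception, we also get
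$$\mathbb E\bigl[u(T\cup f_0\cup\dots\cup f_d);\ \text{all marked}\bigr]\le u(T)+o(1).$$
After a success, the current set consists of $T\cup\bigcup f_s$ and at most $kd$ further soft vertices. By (8),
$$\mathbb E\bigl[u(\text{current set});\ \text{success}\bigr]\le K^{kd}u(T)+o(1).\tag{9}$$

Start from $a$ and make up to $t$ attempts. Keep everything added in failed attempts, and stop at the first success. Before any attempt the current set is $T\cup a$, where $T$ is itself obtained from $\varnothing$ by boundedly many expansions. Thus $\mathbb E\,u(T)=o(1)$. By (9),
$$u(a)=\mathbb E\,u(\text{final set})+o(1)\le C_0(1-c)^t+o(1).$$
Since $t$ is arbitrary, Step 1 follows.

**Step 2.** *If $h$ is bounded and harmonic, then $\nabla_ah(T)=o(1)$ for all atoms $a$.*

Suppose not. After translating, passing to a subsequence and possibly changing sign, we have $\nabla_ah(\varnothing)\ge c>0$. Pass to a further subsequence on which $\max_{|T|\le r}\nabla_ah(T)$ converges for every $r$. Let $\mu\in[c,2C_0]$ be the supremum of these limits.

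Choose $r_n\to\infty$ so slowly that $r_n=o(n)$, the estimates for $h$ hold uniformly for $|T|\le3r_n$, and the maxima at radii $r_n$ and $2r_n$ both tend to $\mu$. Let $T_0$ attain the maximum at radius $r_n$, and put $h'(T)=h(T_0\cup T)$. Step 1 applies to $\mu-\nabla_ah'$, with $T_0\cup a$ added to the forbidden set. It gives
$$\nabla_ah'(T)=\mu+o(1).$$

From any $T$ disjoint from $a$, at most two expansions cover $a$. By harmonicity, some outcome $T'\cup a$ satisfies $h'(T'\cup a)\le h'(T)+o(1)$, where $T'\cap a=\varnothing$ and $|T'|\le|T|+2k$. Hence
$$h'(T')\le h'(T)-\mu+o(1).$$
Repeating this more than $2C_0/\mu$ times contradicts boundedness.

**Step 3.** Normalize $\rho(\varnothing)=0$. Applying Step 2 to $\nabla_b\rho$ for atoms $b$ shows that $\rho$ is additive, up to $o(1)$, on bounded disjoint unions of atoms.

Put $\theta_v=\rho(\{v\})$ for soft $v$. If $X\ne\varnothing$, fix $i_0\in X$ and $j_0\in Y$, and put
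$$\theta_i=\rho(\{i,j_0\}),\qquad\theta_j=\rho(\{i_0,j\})-\rho(\{i_0,j_0\}).$$
The two decompositions of $\{i,i_0,j,j_0\}$ into atoms show that $\rho(\{i,j\})=\theta_i+\theta_j+o(1)$. Thus $\rho(e)=\theta(e)+o(1)$ for every edge.

Now (7) at $T=\varnothing$ gives $\|H\theta\|_\infty=o(1)$. By Lemma 4, $\theta(a)=\langle1_a,GH\theta\rangle=o(1)$ for every atom $a$. So $\rho(a)=o(1)$, a contradiction. ∎

## 5. Proof of Theorem 3

Fix a weight $w$. Call a balanced set $U$ *$K$-regular* if $w|_U$ has a $K$-tame stochastic scaling, and denote that scaling by $x^U$. Put
$$R(U)=Z_w(U)/F_w(U)\ge0.$$
By homogeneity, $R$ is unchanged by scaling $w$.

For $v\in U$, we have the exact recursion $Z_w(U)=\sum_{v\in e\subseteq U}w_eZ_w(U\setminus e)$. For $K$-regular $U$, Lemma 6 turns this into
$$R(U)=\sum_{v\in e\subseteq U}\pi_eR(U\setminus e),\qquad
\pi_e=x^U_e\bigl(1+O(1/n)\bigr),\qquad
\sum_e\pi_e=1+O(n^{-2}).\tag{10}$$

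**Lemma 8.** *There is $\eta=\eta(k,K)>0$ with the following property. Suppose that, for every balanced $T\subseteq U$ with $|T|\le\sqrt n$, the set $U\setminus T$ is $K$-regular and*
$$R(U\setminus T)\le\mathrm e^{\eta|T|}R(U).$$
*Then $R(U\setminus T)=(1+O_{|T|}(n^{-2}))R(U)$ for balanced $T$ of bounded size.*

*Proof.* Take $L,\delta$ from Lemma 7. Put $L'=L+k$ and define $\eta$ by $\mathrm e^{\eta L'}=3/2$. Let $\omega_r$ be the maximum of
$$|R(U\setminus(T\cup a))-R(U\setminus T)|$$
over balanced $T\subseteq U$ with $|T|\le r$ and atoms $a\subseteq U\setminus T$.

Let $r\le\sqrt n/2$, and fix $U'=U\setminus T_0$ with $T_0$ balanced and $|T_0|\le r$. Consider $\rho(T)=R(U'\setminus T)$ on the system $U'$ with weight $x^{U'}$. For $|T|\le L$, Lemma 5(c) gives $x_e^{U'\setminus T}=x_e^{U'}(1+O(1/n))$. So by (10), the sums in (7) are at most
$$\xi=O\bigl(\omega_{r+L'}/n+n^{-2}\mathrm e^{\eta r}R(U)\bigr).$$
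Apply Lemma 7 to $\rho/(\omega_{r+L'}+\xi/\delta)$. For large $n$, it gives
$$\omega_r\le\tfrac12\omega_{r+L'}+O\bigl(n^{-2}\mathrm e^{\eta r}R(U)\bigr).$$
Since $R\ge0$, we also have $\omega_r\le\mathrm e^{\eta(r+2)}R(U)$. Iterate $\lceil10\log n\rceil$ times. The errors form a geometric series of ratio $3/4$, so $\omega_r=O_r(n^{-2})R(U)$ for fixed $r$. ∎

**A maximum principle.** Let $\mathcal U$ be a family of $K$-regular sets that is closed under taking balanced supersets in $V$. Let $U^*$ maximize $R(U)\mathrm e^{\eta|U|}$ on $\mathcal U$. Suppose that $R(U^*)>0$, and that $\mathcal U$ contains every balanced $U^*\setminus T$ with $|T|\le\sqrt n$. We claim that $U^*=V$.

Lemma 8 applies at $U^*$. If $U^*\ne V$, choose an atom $a\subseteq V\setminus U^*$. Starting from $U^*\cup a$, apply (10) at most twice to remove the vertices of $a$. This expresses $R(U^*\cup a)$ as a nonnegative combination, of total mass $1+O(n^{-2})$, of values $R(U^*\setminus T)$ with $|T|\le2k$. Hence
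$$R(U^*\cup a)=(1+O(n^{-2}))R(U^*),$$
contradicting maximality. So $U^*=V$, and Lemma 8 gives
$$R(V\setminus T)=\bigl(1+O_{|T|}(n^{-2})\bigr)R(V)\tag{11}$$
for balanced $T$ of bounded size.

**The case $X=\varnothing$.** Let $w$ be tame. By (T3), all its restrictions are tame. By Lemma 5(a), all subsets of $V$ are therefore $O(1)$-regular. The maximum principle applies to the family of all subsets, and likewise inside each subset of $V$. Deleting vertices one at a time, (11) and $R(\varnothing)=1$ give
$$Z_w(V)=(1+O(1/n))F_w(V).\tag{12}$$

**A crude upper bound when $X\ne\varnothing$.** Let $x$ be tame and stochastic, and fix $\tau>0$. Declare every vertex soft, and give each formerly hard singleton weight $\tau$. The new weight $w$ is $O_\tau(1)$-tame, and $Z_x(V)\le Z_w(V)$. By (12) and the bound on $\Psi$,
$$\log Z_x(V)\le\Phi_w(0)+O_\tau(1)=\Phi_x(0)+2\tau|X|+O_\tau(1).$$
On the other hand, $\log F_x(V)\ge\Phi_x(0)-O(1)$. Since $\tau$ is arbitrary,
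$$R\le\mathrm e^{o(n)}\quad\text{uniformly over tame stochastic weights.}\tag{13}$$

**Interpolation.** Let $x$ be stochastic and $K$-tame, with $m=|X|>0$.

Suppose first that $R(V)\ge1/2$. Let $\mathcal U$ consist of the balanced sets with $|V\setminus U|\le\varepsilon n$. They are all $O(1)$-regular by Lemma 5(c). By (13), the maximizer $U^*$ satisfies
$$\eta|V\setminus U^*|\le\log(2R(U^*))\le o(n).$$
The maximum principle therefore applies. We have shown that *(11) holds whenever $R(V)\ge1/2$.*

Let $x^0$ have weight $1$ on soft singletons, $1/m$ on hard atoms, and $0$ elsewhere. Put $x^t=(1-t)x^0+tx$ for $0\le t\le1$. These weights are all stochastic and $K$-tame. Write $R_t=Z_{x^t}(V)/F_{x^t}(V)$.

At $t=0$ we have $Z=m!/m^m$ and $\det'H=2$, so $F=\sqrt{2\pi m}\,\mathrm e^{-m}$. Stirling's formula gives $R_0=1+O(1/n)$.

Whenever $R_t\ge1/2$, (11) and Lemma 6 give
$$\frac{\partial\log Z}{\partial w_e}=\frac{Z(V\setminus e)}{Z(V)}=\frac{\partial\log F}{\partial w_e}+O(n^{-2})$$
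at $w=x^t$. Since $\sum_e|x_e-x^0_e|=O(n)$, it follows that $\frac d{dt}\log R_t=O(1/n)$. By continuity, $R_t$ never falls to $1/2$, and $R_1=1+O(1/n)$.

Finally, in both cases, deleting a bounded balanced set $S$ one atom at a time gives $F_x(V\setminus S)/F_x(V)=1+O_{|S|}(1/n)$. This uses Lemmas 5(c) and 6 and homogeneity. Together with (11), it proves the last assertion of Theorem 3. ∎

## 6. Riders: proof of Theorem 2

**The system.** Add sets $D_1,D_2$ of $r_1,r_2$ dummy vertices to $\mathcal L$. Put
$$X=\mathcal L_1\cup D_2,\qquad Y=\mathcal L_2\cup D_1,$$
and let the remaining lines be soft. Give unit weight to three kinds of edges:

* the set of $k$ lines through a cell;
* a pair $\{\ell,d\}$ with $\ell\in\mathcal L_i$ and $d\in D_i$;
* a soft singleton.

Any two of these edges share at most one vertex. A partition of $V$ into them uses exactly $q$ cells, so
$$Z_{\rm unit}(V)=r_1!\,r_2!\,u(q;n).$$

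Nonnegative cell weights with sum $q$ and nonnegative slacks extend to a stochastic weight. Give $\{\ell,d\}$ weight $p_\ell/r_i$, and give a soft singleton $\{\ell\}$ weight $p_\ell$. Let $y$ be this extension of the weights witnessing feasibility. Its dummy edges have weight of order $1/n$ in both cases (A) and (B). Conditions (T1)–(T3) follow.

To check (T4), put $\mathcal E=\langle\theta,H(y)\theta\rangle$, and let $\zeta_v=\chi_v\theta_v$ on the hard vertices. The singletons give $\sum_{v\in W}\theta_v^2=O(\mathcal E)$. Hence
$$\sum_{i\in X,\,j\in Y}y[ij](\zeta_i-\zeta_j)^2=O(\mathcal E).$$
On any complete bipartite graph with parts of order $n$ and weights of order $1/n$, this puts $\zeta$ within squared distance $O(\mathcal E)$ of a constant.

In case (B), apply this to $\mathcal L_1\times\mathcal L_2$. The estimate extends to the dummies, since each is joined with weight $1/n$ to a whole line family.

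In case (A), apply it to $\mathcal L_1\times D_1$ and $D_2\times\mathcal L_2$, obtaining constants $t_1,t_2$. The cell edges then give $q(t_1-t_2)^2=O(\mathcal E)$, and $q\ge n/K$.

In both cases $\theta$ is within squared distance $O(\mathcal E)$ of a multiple of $\chi$. This is (T4).

**The formula.** Scale the unit weight so that cells and dummy edges have weight $1/n$ and singletons have weight $1$. The result is comparable to $y$. By Lemma 5(a), the unit weight has a tame stochastic scaling $x_e=\exp\theta(e)$. By uniqueness it is symmetric in the dummies, so it is the extension of its cell weights.

All stochastic weights $x'$ on these edges have the same total mass. Gibbs' inequality therefore gives
$$-\sum x'_e\log x'_e\le-\sum x'_e\log x_e=-\sum_v\theta_v=-\sum x_e\log x_e.$$
For an extension of cell weights, the left side equals $\mathcal S+\sum r_i\log r_i$. So $x$ is the maximizer in Theorem 2. By homogeneity,
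$$Z_{\rm unit}(V)=Z_x(V)\,\mathrm e^{\mathcal S(x)}\,r_1^{r_1}r_2^{r_2}.$$

The two sums in Theorem 3 are
$$\sum_e(|e|-1)x_e=(k-1)q+r_1+r_2$$
and
$$\frac12\sum_{|T|\ge3}(-1)^{|T|}x[T]^2=-\frac{(k-1)(k-2)}4\sum_cx_c^2.$$

The dummy block of $H(x)$ is the identity, and its Schur complement is $M$. For a symmetric matrix with kernel spanned by $\chi$, the principal minor omitting $v$ equals $\det'$ times $\chi_v^2/\|\chi\|_2^2$. Omitting the same line of $\mathcal L_1$ from $H(x)$ and from $M$ gives
$$\frac{\det'H(x)}{2|X|}=\frac{\det'M}{|\mathcal L_1|+|\mathcal L_2|}.$$
Theorem 3 now yields the stated formula.

**Feasibility.** Every line contains at most $n$ cells. So the uniform weights $q/n^2$ satisfy (A) when $\delta n\le q\le(1-\delta)n$.

For the queen and the semiqueen, let $(s,t)\in\Sigma$ be the centre of the rescaled cell $c$, and take
$$y_c=\frac q{n^2}\Bigl(1-\frac12\cos2\pi s\,\cos2\pi t\Bigr).$$
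Every row and column has sum $q/n$. A diagonal with $|s\pm t|=z$ has sum
$$\frac qn\Bigl((1-z)\bigl(1-\tfrac14\cos2\pi z\bigr)+\frac{\sin2\pi z}{8\pi}\Bigr)+O(1/n).$$
The first product is at most $7/8$ on $[0,\frac16]$, at most $5/6$ on $[\frac16,\frac14]$, and at most $15/16$ on $[\frac14,1]$. Every diagonal sum is therefore at most $0.98+O(1/n)$. Thus (B) holds for $\delta n\le q\le n$. ∎

## 7. The continuum limit: proof of Theorem 1

Take queens with $q=n$, so there are no dummies. Let $w$ be $1/n$ on cells and $1$ on diagonal singletons. By Section 6, it has a tame stochastic scaling $x=w^\theta$ with $\theta$ bounded. Theorem 3 gives
$$Q(n)=\bigl(1+O(1/n)\bigr)\,n^n\sqrt{\frac{4\pi n}{\det'H(x)}}\exp\Bigl(\min\Phi_w-\frac32\sum_cx_c^2\Bigr).\tag{14}$$
Regard $\theta$ as four functions $\theta_1,\dots,\theta_4$ of $s$, $t$, $s+t$ and $s-t$, on grids of mesh $1/n$.

**Existence and uniqueness of $g$.** Put $\theta'_2=\theta_2$, and put $\theta'_i(z)=\theta_i(z+1/n)$ for $i=1,3,4$. This leaves three final lines undefined. On the two corner diagonals take $\theta'=0$. On the remaining line take the bounded value that makes its sum under $w^{\theta'}$ equal to $1$.

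Shifting the board by one cell changes only boundedly many cells on each other line. Hence $w^{\theta'}[v]=1+O(1/n)$ for all $v$. Lemma 5(b) gives $\theta-\theta'=c\chi+O(1/n)$. Since the second components agree, $c=O(1/n)$.

The $\theta_i$ are thus uniformly Lipschitz. By Arzelà–Ascoli, a subsequence converges to a Lipschitz solution $\varphi$ of (1).

Conversely, sample any Lipschitz solution $\varphi$ on the grids. Riemann sums give $w^\varphi[v]=1+O(1/n)$. By Lemma 5(b), for all large $n$,
$$\theta=\varphi+c_n\chi+O(1/n),\qquad nx_c=g(c)+O(1/n).\tag{15}$$
So $g$ is unique, and
$$\sum_cx_c^2=\iint g^2+O(1/n).\tag{16}$$

**The exponent.** Differentiating the first equation in (1) gives, almost everywhere,
$$\varphi_1'(s)=-\int g(s,t)\bigl(\varphi_3'(s+t)+\varphi_4'(s-t)\bigr)\,dt.$$
In each term, use the argument of the derivative as the variable of integration. Then $s$ occurs only in a Lipschitz factor and in the endpoints. So $\varphi_1'$ is Lipschitz, and likewise $\varphi_2'$.

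For $0\le z\le1$,
$$\mathrm e^{-\varphi_3(z)}=1+\int_{z-1/2}^{1/2}\mathrm e^{\varphi_1(s)+\varphi_2(z-s)+\varphi_4(2s-z)}\,ds.$$
The same argument applies, with an additional Lipschitz boundary term. It also applies for $z\le0$ and to $\varphi_4$. Thus $\varphi_3'$ and $\varphi_4'$ are Lipschitz on each of $[-1,0]$ and $[0,1]$. Moreover, $\varphi_3(\pm1)=\varphi_4(\pm1)=0$.

Now
$$\frac{\Phi_w(\varphi)}n=\frac1{n^2}\sum_cg(c)-\frac1n\sum_{v\ \rm hard}(1+\varphi_v)+\frac1n\sum_{v\ \rm soft}(\mathrm e^{\varphi_v}-1-\varphi_v).$$
The first two sums are midpoint rules. The third is a trapezoid rule, since its integrand vanishes at $\pm1$. Each has error $O(n^{-2})$. In the first sum, the $O(n)$ cells meeting the main diagonals contribute an error $O(n^{-3})$ each, and the other cells contribute $O(n^{-4})$ each.

By (1), $\iint g=\int\mathrm e^{\varphi_3}=\int\mathrm e^{\varphi_4}=1$. The limiting value is therefore $-3-\sum_i\int\varphi_i=-\alpha$. By (15) and Taylor expansion at the minimizer, $\Phi_w(\varphi)-\min\Phi_w=O(1/n)$. Hence
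$$\min\Phi_w=-\alpha n+O(1/n).\tag{17}$$

**The determinant.** Assign to each discrete line the interval of measure $1/n$ centred on it in $\Omega$. For a diagonal, use the copy with its chessboard colour. These intervals have disjoint interiors and cover all but measure $O(1/n)$ of $\Omega$.

Let $N_n$ be the operator whose kernel equals $n(\widetilde H-I)_{uv}$ on the product of the intervals for $u$ and $v$, and is zero elsewhere. It has the same nonzero eigenvalues as $\widetilde H-I$. Put $N=\mathcal K+\chi\otimes\chi$ and $E=N_n-N$.

Two diagonals that cross inside the board meet at a cell centre exactly when they have the same colour. So by (15), the bounded kernel of $E$ is $O(1/n)$ outside a set of measure $O(1/n)$. The exceptional pairs involve an uncovered line or meet near $\partial\Sigma$. Therefore
$$\|E\|_{L^1(\Omega^2)}=O(1/n),\qquad\|E\|_{\rm HS}^2=O(1/n).$$
By tameness, $I+N_n\succeq cI$. Thus $I+N\succeq cI$, and in particular $\mathcal D>0$.

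Write $\det_2(I+N)=\prod(1+\lambda)\mathrm e^{-\lambda}$, the product over the eigenvalues of $N$. Taylor's formula gives
$$\log\det\nolimits_2(I+N_n)-\log\det\nolimits_2(I+N)=\operatorname{tr}\bigl(((I+N)^{-1}-I)E\bigr)+O(\|E\|_{\rm HS}^2).$$
The operator $(I+N)^{-1}-I=-N+N(I+N)^{-1}N$ has a bounded kernel. So the right side is $O(1/n)$.

Since $N\chi=\chi$, we have $\det_2(I+N)=2\mathcal D/\mathrm e$. Also $\operatorname{tr}(\widetilde H-I)=2$ and $\det\widetilde H=2\det'H$. Consequently
$$\det{}'H(x)=\bigl(1+O(1/n)\bigr)\,\mathrm e\,\mathcal D.\tag{18}$$

Substituting (16)–(18) into (14) and applying Stirling's formula proves the formula for $Q(n)$.

Finally, let $c_1,\dots,c_j$ be nonattacking cells, and let $S$ be the set of lines through them. All $n$-queens configurations have the same $x$-weight. The probability that these cells are all occupied is therefore
$$\frac{Z_x(V\setminus S)}{Z_x(V)}\prod_ix_{c_i}.$$
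The last assertion of Theorem 3, together with (15), completes the proof. ∎
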